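\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\an}{\mathrm{an}}

\title{A Lefschetz theorem for intersections with the graph of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Intersecting a correspondence with the graph of Frobenius produces Deligne--Lusztig varieties, moduli of shtukas and the Frobenius specializations of difference varieties. Hrushovski showed that, under a dominance assumption, these intersections are non-empty for all high powers of Frobenius, even when the underlying variety is not proper. We ask whether they also inherit the Lefschetz hyperplane theorem from the fibres of the correspondence.

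We show that they do, under a transversality condition on the correspondence. The theorem holds over an arbitrary open subvariety and for every lisse sheaf of torsion prime to the characteristic. No assumption is made on the singularities of the boundary or on the ramification of the sheaf. As applications, Fermat hypersurfaces of degree $q+1$ satisfy the Lefschetz theorem in any given open subset of projective space once $q$ is large, and the Deligne--Lusztig strata form a cellular filtration of any given affine open subset of a flag variety.

The proof retracts a non-archimedean tube onto the divisor. The width of the tube decays at infinity at a rate independent of $q$, while the available positivity grows with $q$.
\end{abstract}

\section{Introduction}

The Lefschetz hyperplane theorem states that $H^i(Z,Y)=0$ for $i<\dim Z$ when $Z$ is smooth and projective and $Y$ is an ample divisor. When $Z$ is only quasi-projective, the statement can fail, because $Y$ may be badly placed at infinity. There are two standard remedies. One may take $Y$ to be a general hyperplane section, as in Deligne's theorem in the appendix of \cite{Katz}. Over the complex numbers, one may instead replace $Y$ by a neighbourhood of it \cite{GM}. Neither remedy applies to a divisor that is given in advance.

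In this paper we treat a class of divisors in positive characteristic that are given in advance and are usually far from transversal at infinity. They arise by intersecting a fixed correspondence with the graph of a high power of Frobenius. Hrushovski \cite{Hru} proved that such intersections are non-empty when both projections of the correspondence are dominant. Geometric proofs of this fact and of the accompanying point count were given in \cite{Var18,SV}. We study the corresponding question in higher cohomological degrees.

\subsection{Twisted intersections}

Throughout, $k=\overline{\F}_p$ and varieties are defined over $k$. We fix a power $q_0$ of $p$, and $q$ ranges over the powers of $q_0$. Let $X$ be a smooth variety of pure dimension $N$ and let $B\subseteq X$ be an open subset, both defined over $\F_{q_0}$. We write $F_q:X\to X$ for the $k$-linear $q$-Frobenius.

\begin{definition}\label{def:corr}
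A \emph{Lefschetz correspondence} of relative dimension $d$ over $B$ consists of morphisms $p_1:M\to B$ and $p_2:M\to X$ and a divisor $Y=Y_1\cup\dots\cup Y_s$ in $M$ such that:
\begin{enumerate}
\item $p_1$ is projective, and $Y$ is the support of an effective $p_1$-ample divisor;
\item $p_2$ is smooth of relative dimension $d$, and every intersection $\bigcap_{i\in I}Y_i$ is empty or smooth over $X$ of relative dimension $d-|I|$.
\end{enumerate}
Its \emph{twisted intersections} are
$$Z_q=\{m\in M: p_2(m)=F_q(p_1(m))\},\qquad Y_q=Y\cap Z_q .$$
\end{definition}

Both conditions survive when $B$ is replaced by a smaller open set and $M$ by the preimage of that set under $p_1$. In particular, the boundary $X\setminus B$ can be arbitrarily singular.

\subsection{Main results}

All cohomology is \'etale cohomology, and $\Lambda=\Z/n$ with $p\nmid n$. A lisse sheaf is a locally constant constructible sheaf of $\Lambda$-modules.

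\begin{theorem}\label{thm:main}
Let $(M,Y)$ be a Lefschetz correspondence of relative dimension $d$ over $B$, and let $\cF$ be a lisse sheaf on $M$. Then every $Z_q$ is empty or smooth of pure dimension $d$, and for all sufficiently large $q$,
$$H^i(Z_q,Y_q;\cF)=0\qquad\text{for all } i<d.$$
For $\cF=\Lambda$, the lower bound on $q$ does not depend on $n$.
\end{theorem}

The simplest correspondence already gives explicit Lefschetz hypersurfaces.

\begin{theorem}\label{thm:fermat}
Let $B\subseteq\PP^N$ be open and defined over $\F_{q_0}$, and let $\cF$ be a lisse sheaf on $B$. Let $H_q$ be the hypersurface $x_0^{q+1}+\dots+x_N^{q+1}=0$. For all sufficiently large $q$, the restriction map
$$H^i(B,\cF)\to H^i(B\cap H_q,\cF)$$
is bijective for $i<N-1$ and injective for $i=N-1$.
\end{theorem}

Next, let $X$ be the flag variety of a split connected reductive group over $\F_{q_0}$. For $w$ in the Weyl group, the Deligne--Lusztig variety $X_q(w)$ consists of the $x\in X$ such that $x$ and $F_q(x)$ are in relative position $w$. For an open set $B\subseteq X$, put
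$$B_{q,j}=B\cap\bigcup_{\ell(w)\le j}X_q(w).$$

\begin{theorem}\label{thm:dl}
Let $B\subseteq X$ be open and defined over $\F_{q_0}$, and let $\cF$ be a lisse sheaf on $B$. For all sufficiently large $q$ and all $j$,
$$H^i(B,B_{q,j};\cF)=0\qquad\text{for } i\le j.$$
If $B$ is affine, then moreover $H^i(B_{q,j},B_{q,j-1};\cF)=0$ for $i\neq j$, and the complex with terms $H^j(B_{q,j},B_{q,j-1};\cF)$ computes $H^*(B,\cF)$.
\end{theorem}

Thus the rational points $B_{q,0}=B(\F_q)$ behave as the vertices of a cell decomposition of $B$, and the higher strata behave as its cells.

\subsection{Our contributions}

The closest earlier results are the following.
\begin{itemize}
\item When $B=X$ is projective, $Y_q$ supports an ample divisor for large $q$, and Theorem \ref{thm:main} follows from Artin vanishing. This is the argument that Deligne and Lusztig used to prove that their varieties are affine for large $q$ \cite[\S 9]{DL}.
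\item When $B$ is not proper, the results of \cite{Hru,Var18,SV} give non-emptiness and point counts.
\item Caraiani and Scholze \cite{CS} proved a vanishing theorem with mixed supports for non-compact Igusa varieties, using their partial compactifications.
\item Cellular filtrations of affine varieties exist by the basic lemma of Beilinson \cite[Lemma 3.3]{Bei}, found independently by Nori. They are built from generic choices, whereas the filtration in Theorem \ref{thm:dl} is explicit.
\end{itemize}
Our contribution is the vanishing over an arbitrary open set, in all degrees below the dimension, without constructing any compactification of $Z_q$. The question we answer is a natural sequel to Hrushovski's theorem, but it is not a named conjecture, and we do not know a place where it has been posed in print.

The use of rigid geometry, and of the contraction caused by a high power of Frobenius near a boundary, is due to Fujiwara \cite{Fuj}; see also \cite{Var07}. Passing through a neighbourhood of the divisor is modelled on \cite{GM}.

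\subsection{Proof idea}

We may assume that $B$ is affine. After analytification over a non-archimedean field, let $\rho(m)$ be the size of the coordinates of $p_1(m)$. Consider the tube $T$ of points of $Z_q$ whose distance to $Y$ is at most $\rho^{-c}$.

The first step is to show that $T$ has the cohomology of $Y_q$, for an exponent $c$ \emph{independent of $q$}. We push a point onto $Y$ and then correct it so that the Frobenius equation holds again. The correction is the fixed point of a contraction, and raising $q$ only improves the contraction.

The second step is to find a quasi-finite map from $Z_q\setminus Y_q$ to an affine space which tends to infinity along $Y_q$ and is bounded outside $T$. Its coordinates are functions on $M\setminus Y$ that vanish where $p_2$ leaves $B$. On $Z_q$, the point $p_2(m)$ approaches the boundary $q$ times faster than $p_1(m)$. For large $q$, this vanishing outweighs the loss caused by the thinness of the tube. Artin vanishing on the affine space then completes the proof.

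\subsection{Organization}

Section \ref{sec:prelim} collects the cohomological facts that we use and an estimate for Taylor series. Section \ref{sec:criterion} gives a vanishing criterion in terms of tubes. We construct the tube in Section \ref{sec:tube} and prove Theorem \ref{thm:main} in Section \ref{sec:proof}. Section \ref{sec:appl} contains the applications, together with examples showing the role of the hypotheses.

\section{Preliminaries}\label{sec:prelim}

\subsection{Artin vanishing}

For a closed subset $Y\subseteq Z$ with open complement $j$, we write $H^*(Z,Y;\cF)=H^*(Z,j_!j^*\cF)$. Constant coefficients $\Lambda$ are omitted from the notation.

\begin{fact}[{\cite[XIV, 3.1]{SGA4}}]\label{fact:artin}
If $\mathcal G$ is a constructible sheaf of $\Lambda$-modules on an affine variety $W$, and its support has dimension at most $d$, then $H^i(W,\mathcal G)=0$ for $i>d$.
\end{fact}

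\begin{lemma}\label{lem:artin}
Let $W$ be smooth of pure dimension $d$ and let $f:W\to\A^e$ be quasi-finite. Then $H^i_c(\A^e,Rf_*\Lambda)=0$ for $i<d$.
\end{lemma}

\begin{proof}
By Verdier duality, this group is dual to $H^{2d-i}(\A^e,Rf_!\Lambda(d))$. Since $f$ is separated and quasi-finite, $Rf_!\Lambda$ is a single sheaf, supported in dimension at most $d$. Apply Fact \ref{fact:artin}.
\end{proof}

\subsection{Analytic spaces}

Fix a complete algebraically closed non-archimedean field $L\supseteq k$ with $2\in|L^\times|$. For a variety $W$, let $W^{\an}$ be the Berkovich analytification of $W_L$. Let $\DD$ be the closed unit disc. We use the following results from \cite[\S\S 4.3, 5.3, 6.1, 7.1, 7.5]{Ber}.

\begin{fact}\label{fact:berk}
For constructible sheaves of $\Lambda$-modules, the following hold.
\begin{enumerate}
\item Analytification preserves cohomology and cohomology with compact supports. It commutes with $Rf_*$ for every morphism $f$ of varieties.
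\item The cohomology of a closed analytic domain agrees with that of the germ of the ambient space along it. In particular, finite coverings by closed analytic domains have Mayer--Vietoris spectral sequences.
\item For a Hausdorff analytic space $U$, the pullback $H^*(U)\to H^*(\DD\times U)$ is bijective.
\end{enumerate}
\end{fact}

The third item combines the weak base change theorem with the acyclicity of a closed disc over an algebraically closed field. This is where it is essential that $p\nmid n$.

\subsection{Moving points in \'etale coordinates}

Let $W$ be an affine variety and let $\rho:W^{\an}\to[2,\infty)$ be continuous. A function $a$ is \emph{moderate} on a subset $S\subseteq W^{\an}$ if $|a|\le\rho^c$ on $S$ for some constant $c$. For a tuple $u$, we put $|u|=\max_j|u_j|$. All inequalities between functions are pointwise.

The following lemma is a form of Eisenstein's theorem on algebraic power series.

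\begin{lemma}\label{lem:move}
Let $t:W\to\A^r$ be \'etale, and suppose that every regular function on $W$ is moderate on $S$. For every finite set $\mathcal A\subseteq\OO(W)$ there is a constant $c_1>0$ with the following property.

Let $c\ge c_1+1$, let $U$ be a reduced strictly analytic space, and let $m:U\to W^{\an}$ be a morphism with image in $S$. For each $r$-tuple $u$ of analytic functions on $U$ with $|u|\le\rho(m)^{-c}$, there is a morphism $m\oplus u:U\to W^{\an}$. These morphisms are compatible with pullback in $U$, satisfy $m\oplus0=m$ and $t(m\oplus u)=t(m)+u$, and obey
\begin{equation}\label{eq:lip}
|a(m\oplus u)-a(m\oplus u')|\le\rho(m)^{c_1}|u-u'|\qquad(a\in\mathcal A).
\end{equation}
\end{lemma}

\begin{proof}
Put $R=\OO(W)$. Since $t$ is \'etale, there is a unique $k$-algebra homomorphism $\tau:R\to R[[u_1,\dots,u_r]]$ which is the identity modulo $u$ and satisfies $\tau(t)=t+u$. Also, $R$ has a presentation $k[t,g_1,\dots,g_e]/(P_1,\dots,P_e)$ in which the matrix $\partial P/\partial g$ is invertible over $R$. Filter $R$ by degree in the generators $t,g$.

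Write $\tau(g)=g+v$. The equations $P(t+u,g+v)=0$ take the form
$$v=Ju+Q(u,v),$$
where $J$ is a matrix over $R$ and $Q$ is a tuple of polynomials over $R$ with no terms of degree less than $2$. Suppose that the coefficients of $J$ and $Q$ have degree at most $D$.

By induction on $h$, the part of $v$ of degree $h$ in $u$ has coefficients of degree at most $D(2h-1)$. Indeed, a term of $Q$ with $j\ge2$ factors, of orders $h_1+\dots+h_j=h$, contributes degree at most
$$D+\sum_iD(2h_i-1)\le D(2h-1).$$
Hence, for each $a\in R$, the coefficient $a_I$ of $u^I$ in $\tau(a)$ has degree $O(|I|)$ when $I\ne0$.

Enlarge $\mathcal A$ so that it contains the generators. They are moderate, so there is $c_1$ with $|a_I|\le\rho^{c_1|I|}$ on $S$ for all $a\in\mathcal A$ and $I\neq0$. The non-constant terms of $\sum_Ia_I(m)u^I$ are then bounded by $2^{-|I|}$. Reduced strictly affinoid algebras are complete for the supremum norm, so these series converge to analytic functions on $U$. They define a homomorphism $R\to\OO(U)$, and hence the morphism $m\oplus u$. Finally, $|u^I-u'^I|\le\rho(m)^{-c(|I|-1)}|u-u'|$, which gives \eqref{eq:lip}.
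\end{proof}

\section{A vanishing criterion in terms of tubes}\label{sec:criterion}

\begin{proposition}\label{prop:criterion}
Let $Z$ be smooth of pure dimension $d$, let $Y\subseteq Z$ be closed, and let $f:Z\setminus Y\to\A^e$ be quasi-finite. Assume that:
\begin{enumerate}
\item for every $R>0$, the set $V_R=\{z\in(Z\setminus Y)^{\an}:|f(z)|\le R\}$ is closed in $Z^{\an}$;
\item there is a closed analytic domain $T\subseteq Z^{\an}$ containing $Y^{\an}$ such that $H^*(T,Y^{\an})=0$ and $|f|$ is bounded on $Z^{\an}\setminus T$.
\end{enumerate}
Then $H^i(Z,Y)=0$ for $i<d$.
\end{proposition}

\begin{proof}
By the exact sequence of a triple, the map $H^i(Z^{\an},T)\to H^i(Z^{\an},Y^{\an})$ is bijective. For large $R$ we have $Y^{\an}\subseteq Z^{\an}\setminus V_R\subseteq T$. Hence this map factors through the limit $\varinjlim_RH^i_{V_R}(Z^{\an})$ of cohomology groups with supports.

Let $E_R\subseteq(\A^e)^{\an}$ be the closed polydisc of radius $R$. These polydiscs are cofinal among the compact subsets of $(\A^e)^{\an}$. By excision and Fact \ref{fact:berk}(1),
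$$\varinjlim_RH^i_{V_R}(Z^{\an})=\varinjlim_RH^i_{E_R}\big((\A^e)^{\an},Rf^{\an}_*\Lambda\big)=H^i_c(\A^e,Rf_*\Lambda).$$
The last group vanishes for $i<d$ by Lemma \ref{lem:artin}. Therefore $H^i(Z,Y)=H^i(Z^{\an},Y^{\an})=0$.
\end{proof}

\section{Tubes in twisted intersections}\label{sec:tube}

In this section, $(M,Y)$ is a Lefschetz correspondence and $B$ is affine. Choose generators $b_1,\dots,b_r$ of $\OO(B)$ defined over $\F_{q_0}$, and define a function on $M^{\an}$ by
$$\rho=\max\{2,|p_1^*b_1|,\dots,|p_1^*b_r|\}.$$
All constants below are independent of $q$.

\subsection{Charts}

The variety $M$ is projective over an affine variety, so it has an ample line bundle. We can therefore cover it by finitely many affine open sets $M_\alpha=\{\sigma_\alpha\ne0\}$, as small as we wish, where the $\sigma_\alpha$ are sections of a single line bundle. By Definition \ref{def:corr}(2), we may arrange that:
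\begin{itemize}
\item $p_2(M_\alpha)$ lies in an affine open set $X_\alpha\subseteq X$ with \'etale coordinates $y_1,\dots,y_N$, all defined over $\F_{q_0}$;
\item there are $x_1,\dots,x_d\in\OO(M_\alpha)$ such that $(p_2^*y,x):M_\alpha\to\A^{N+d}$ is \'etale;
\item the divisors $Y_i$ that meet $M_\alpha$ are cut out there by distinct coordinates $x_j$.
\end{itemize}
Let $e_{\alpha,i}$ be the coordinate that cuts out $Y_i$ in $M_\alpha$. If $Y_i$ does not meet $M_\alpha$, put $e_{\alpha,i}=1$. The closed analytic domains
$$K_\alpha=\{m\in M_\alpha^{\an}:|\sigma_\beta/\sigma_\alpha|(m)\le1\text{ for all }\beta\}$$
cover $M^{\an}$.

Put $W_\alpha=M_\alpha\cap p_1^{-1}(X_\alpha)$. It is closed in $M_\alpha\times X_\alpha$, so it is affine and its ring is generated by $\OO(M_\alpha)$ and $p_1^*\OO(X_\alpha)$. It contains $Z_q\cap M_\alpha$, because $F_q^{-1}(X_\alpha)=X_\alpha$.

\begin{lemma}\label{lem:chart}
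The scheme $Z_q\cap M_\alpha$ is open and closed in
$$Z'_{q,\alpha}=\{m\in W_\alpha: p_2^*y_j=(p_1^*y_j)^q\text{ for }1\le j\le N\},$$
and $x:Z'_{q,\alpha}\to\A^d$ is \'etale. In particular, $Z_q$ is empty or smooth of pure dimension $d$.
\end{lemma}

\begin{proof}
The diagonal is open and closed in $X_\alpha\times_{\A^N}X_\alpha$, which gives the first assertion. The differentials of the displayed equations are the $d(p_2^*y_j)$. Together with the $dx_j$ they form a basis of the cotangent space, which gives the second.
\end{proof}

\begin{lemma}\label{lem:moderate}
Every regular function on $M_\alpha$ is moderate on $K_\alpha$. Every regular function on $W_\alpha$ is moderate on $S_\alpha=\bigcup_q(K_\alpha\cap Z_q^{\an})$.
\end{lemma}

\begin{proof}
The map from $M$ to the product of $B$ with a projective space, given by $p_1$ and the $\sigma_\beta$, is proper and affine. So it is finite, and $\OO(M_\alpha)$ is integral over the ring generated by the $p_1^*b_h$ and the $\sigma_\beta/\sigma_\alpha$. These generators are bounded by $\rho$ on $K_\alpha$. A root of a monic polynomial with moderate coefficients is moderate, which proves the first assertion.

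If $a\in\OO(X_\alpha)$ is defined over $\F_{q_0}$, then $(p_1^*a)^q=p_2^*a$ on $Z_q\cap M_\alpha$. Hence $|p_1^*a|\le\max\{1,|p_2^*a|\}$ on $S_\alpha$. The second assertion now follows from the first.
\end{proof}

\subsection{Retracting the tube}

For a positive integer $c$, define closed strictly analytic domains in $Z_q^{\an}$ by
$$T_{\alpha,i}=\{m\in K_\alpha\cap Z_q^{\an}:|e_{\alpha,i}(m)|\le\rho(m)^{-c}\},\qquad T=\bigcup_{\alpha,i}T_{\alpha,i}.$$
Then $Y_q^{\an}\subseteq T$.

\begin{proposition}\label{prop:tube}
There is $c$ such that $H^*(T,Y_q^{\an})=0$ for every $q$ and every $\Lambda$.
\end{proposition}

\begin{proof}
We first choose $c$. The ratio $w=e_{\beta,j}/e_{\alpha,j}$ is a unit on $M_\alpha\cap M_\beta$. Write it as $w'\cdot(\sigma_\alpha/\sigma_\beta)^h$ with $w'\in\OO(M_\alpha)$. On $K_\alpha\cap K_\beta$ we have $|\sigma_\alpha/\sigma_\beta|=1$. Writing $w^{-1}$ in the same way and applying Lemma \ref{lem:moderate}, we find $c_2$ such that
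\begin{equation}\label{eq:unit}
|w'|=|w|\ge\rho^{-c_2}\quad\text{on }K_\alpha\cap K_\beta,\text{ for all }\alpha,\beta,j.
\end{equation}
Apply Lemma \ref{lem:move} to each $W_\alpha$, with the coordinates $(p_2^*y,x)$ and the set $S_\alpha$. Take for $\mathcal A$ the functions
$$\eta_j=p_1^*y_j,\qquad p_1^*b_h,\qquad \sigma_\beta/\sigma_\alpha,\qquad w'.$$
Let $c_1$ be a constant that works for every $\alpha$, and choose $c\ge2c_1+c_2+1$.

\medskip\noindent\emph{Construction of a homotopy.}
Fix a non-empty $T_{\alpha,i}$, and number the coordinates so that $e_{\alpha,i}=x_1$. On $\DD\times T_{\alpha,i}$, with coordinates $(\lambda,m)$, put
$$\xi=((\lambda-1)x_1(m),0,\dots,0).$$
Then $|\xi|\le\rho^{-c}$, where $\rho$ stands for $\rho(m)$. For an $N$-tuple $u$ of analytic functions with $|u|\le\rho^{-c}$, define
$$\Psi(u)_j=\big(\eta_j(m\oplus(u,\xi))-\eta_j(m)\big)^q .$$
Taking $q$-th powers is additive, and $q\ge2$. So \eqref{eq:lip} gives
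$$|\Psi(u)|\le\rho^{2c_1-2c}\le\rho^{-c},\qquad
|\Psi(u)-\Psi(u')|\le(\rho^{c_1}|u-u'|)^q\le\rho^{2c_1-c}|u-u'|\le\tfrac12|u-u'|.$$
The iterates of $\Psi$, starting from $0$, therefore converge uniformly to a fixed point $u$. Put $H(\lambda,m)=m\oplus(u,\xi)$. Then
$$p_2^*y_j(H)=p_2^*y_j(m)+u_j=\eta_j(m)^q+\big(\eta_j(H)-\eta_j(m)\big)^q=\eta_j(H)^q,$$
so $H$ takes values in $(Z'_{q,\alpha})^{\an}$. At $\lambda=1$ we have $\xi=0$ and $u=0$, so $H(1,m)=m$. Since discs are connected, Lemma \ref{lem:chart} shows that $H$ takes values in $Z_q^{\an}$. By construction,
\begin{equation}\label{eq:flow}
e_{\alpha,i}(H)=\lambda\,e_{\alpha,i}(m),\qquad e_{\alpha,j}(H)=e_{\alpha,j}(m)\quad(j\ne i).
\end{equation}

\medskip\noindent\emph{Sets preserved by the homotopy.}
Passing from $m$ to $H(\lambda,m)$ changes each function in $\mathcal A$ by at most $\rho^{c_1-c}$. This is less than $1$, so $\rho$ is unchanged and each set $K_\alpha\cap K_\beta$ is preserved. It is also less than $\rho^{-c_2}$, so by \eqref{eq:unit} the value of $|w|$ is unchanged on $K_\alpha\cap K_\beta$. By \eqref{eq:flow}, no $|e_{\beta,j}|$ increases there. It follows that $H$ preserves every set $T_{\alpha,i}\cap T_{\beta,j}$.

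\medskip\noindent\emph{Conclusion.}
Let $U$ be a non-empty intersection of some of the sets $T_{\beta,j}$, one of which is $T_{\alpha,i}$. Put $U'=U\cap Y_q^{\an}$. By the above and \eqref{eq:flow}, $H$ restricts to a map of pairs
$$(\DD\times U,\DD\times U')\to(U,U').$$
It is the identity at $\lambda=1$, and it sends $U$ into $U'$ at $\lambda=0$. By Fact \ref{fact:berk}(3), applied to $U$ and to $U'$, these two maps induce the same endomorphism of $H^*(U,U')$. One endomorphism is the identity and the other is zero, so $H^*(U,U')=0$. The Mayer--Vietoris spectral sequence now gives $H^*(T,Y_q^{\an})=0$.
\end{proof}

\section{The Lefschetz theorem for twisted intersections}\label{sec:proof}

\subsection{Functions bounded outside the tube}

We keep the notation of Section \ref{sec:tube}, with $c$ fixed as in Proposition \ref{prop:tube}. Let
$$E=M\setminus p_2^{-1}(B),$$
a reduced closed subscheme with ideal sheaf $\mathcal I_E$. It is disjoint from every $Z_q$, since $F_q(B)\subseteq B$.

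Let $A$ be an effective $p_1$-ample divisor with support $Y$. As $B$ is affine, $A$ is ample and $M\setminus Y$ is affine. After replacing $A$ by a multiple, we may choose finitely many global sections $s_j$ that generate $\mathcal I_E(A)$. We regard them as regular functions on $M\setminus Y$. Choose finitely many generators $t_l$ of $\OO(M\setminus Y)$, with $t_1=1$, and let $f$ be the map with coordinates $s_jt_l$. These choices do not depend on $q$.

\begin{lemma}\label{lem:poles}
For every $q$, the restriction of $f$ to $Z_q\setminus Y_q$ is quasi-finite and satisfies condition (1) of Proposition \ref{prop:criterion}.
\end{lemma}

\begin{proof}
At a point outside $Y\cup E$, some coordinate $s_j=s_jt_1$ of $f$ is non-zero. The values $t_l=(s_jt_l)/s_j$ are then determined by $f$. So $f$ is injective on the $k$-points of $Z_q\setminus Y_q$.

A point of $Y_q$ is not in $E$, so some $s_j$ generates $\OO(A)$ on a Zariski neighbourhood of it. On that neighbourhood, $1/s_j$ is regular and vanishes along $Y$. The sets $\{|1/s_j|<1/R\}$ obtained in this way are open, cover $Y_q^{\an}$, and are disjoint from $V_R$. Hence $V_R$ is closed in $Z_q^{\an}$.
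\end{proof}

\begin{lemma}\label{lem:bounded}
For all sufficiently large $q$, the function $|f|$ is bounded on $Z_q^{\an}\setminus T$.
\end{lemma}

\begin{proof}
There are finitely many charts, so it is enough to work on $(K_\alpha\cap Z_q^{\an})\setminus T$. On this set, $|e_{\alpha,i}|>\rho^{-c}$ for every $i$. By Lemma \ref{lem:moderate}, every regular function on $M_\alpha\setminus Y$ is therefore moderate on it, with an exponent independent of $q$.

Choose $a$ so large that $\tilde s_j=s_j\prod_ie_{\alpha,i}^a$ is a section of $\mathcal I_E$ over $M_\alpha$. There is then a constant $c_3$ with
$$|s_jt_l|\le|\tilde s_j|\,\rho^{c_3}.$$
The function $p_2^*b_h$ is regular on $M_\alpha\setminus E$, and $\tilde s_j$ vanishes on $E$. So, for some $\nu\ge1$, all the products $\tilde s_j^{\,\nu}\cdot p_2^*b_h$ extend to regular functions on $M_\alpha$. Lemma \ref{lem:moderate} gives a constant $c_4$ with
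$$|\tilde s_j|^\nu\,|p_2^*b_h|\le\rho^{c_4}.$$
At a point where $\rho>2$, choose $h$ with $|p_1^*b_h|=\rho$. On $Z_q$ we have $p_2^*b_h=(p_1^*b_h)^q$, and thus
$$|s_jt_l|\le\rho^{\,c_3+(c_4-q)/\nu}.$$
This is at most $1$ as soon as $q\ge c_4+\nu c_3$. At the points where $\rho=2$, the functions $s_jt_l$ are bounded because they are moderate.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Smoothness is local on $B$, so it follows from Lemma \ref{lem:chart}.

Suppose first that $B$ is affine and $\cF=\Lambda$. For large $q$, Proposition \ref{prop:tube} and Lemmas \ref{lem:poles} and \ref{lem:bounded} verify the hypotheses of Proposition \ref{prop:criterion} for the pair $(Z_q,Y_q)$. This gives the vanishing. The lower bound on $q$ comes only from Lemma \ref{lem:bounded}, so it does not involve $n$.

For general $B$, choose a finite affine open covering defined over $\F_{q_0}$. All intersections of its members are affine, and the correspondence restricts to a Lefschetz correspondence over each of them. For large $q$, the vanishing holds over all these intersections. It then holds over $B$ by the \v{C}ech spectral sequence.

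Finally, let $\cF$ be lisse. Choose a torsor $M'\to M$ under a finite group such that the pullback of $\cF$ is constant on each connected component of $M'$. Together with the preimage of $Y$, each component is again a Lefschetz correspondence over $B$. On each of them, the pullback of $\cF$ is a direct sum of sheaves $\Z/n'$ with $n'\mid n$. So the vanishing holds for $M'$ when $q$ is large, and it descends to $M$ by the Hochschild--Serre spectral sequence.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\subsection{Fermat hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:fermat}]
Take $X=\PP^N$ and $M=B\times\PP^N$ with its two projections, and let
$$Y=\{(x,y): x_0y_0+\dots+x_Ny_N=0\}.$$
This divisor is a hyperplane in every fibre of $p_1$. Over $X$, it is open in a $\PP^{N-1}$-bundle. Thus $(M,Y)$ is a Lefschetz correspondence of relative dimension $N$. The projection $p_1$ identifies $(Z_q,Y_q)$ with $(B,B\cap H_q)$. Apply Theorem \ref{thm:main} to $p_1^*\cF$.
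\end{proof}

\subsection{Deligne--Lusztig strata}

\begin{proof}[Proof of Theorem \ref{thm:dl}]
Let $w=s_1\cdots s_d$ be a reduced expression with $d\geq1$. Let $M$ be the variety of sequences $(x_0,\dots,x_d)$ in $X$ such that $x_0\in B$ and each pair $(x_{i-1},x_i)$ has relative position $1$ or $s_i$. Put
$$p_1=x_0,\qquad p_2=x_d,\qquad Y_i=\{x_{i-1}=x_i\}.$$
The morphism $p_1$ is a tower of $\PP^1$-bundles, and $Y_i$ is pulled back from a section of the $i$-th one. So $\sum_ia_iY_i$ is $p_1$-ample when $a_1\gg\dots\gg a_d>0$. An intersection of some of the $Y_i$ is the variety attached to a subword. Over $X$, by way of $p_2$, it is open in a tower of $\PP^1$-bundles. Hence $(M,Y)$ is a Lefschetz correspondence.

As in \cite[\S 9]{DL}, the projection $p_1$ gives a proper morphism from $Z_q$ onto $B\cap\overline{X_q(w)}$. It is an isomorphism over $B\cap X_q(w)$, and the preimage of the complement of this stratum is $Y_q$. By proper base change and Theorem \ref{thm:main},
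$$H^i\big(B\cap\overline{X_q(w)},\,B\cap(\overline{X_q(w)}\setminus X_q(w));\cF\big)=0\qquad(i<d)$$
for large $q$. The Weyl group is finite, so one bound on $q$ works for every $w$.

The group $H^i(B_{q,d},B_{q,d-1};\cF)$ is the direct sum of the displayed groups over the elements $w$ of length $d$. It therefore vanishes for $i<d$. The exact sequences of triples give $H^i(B,B_{q,j};\cF)=0$ for $i\le j$.

If $B$ is affine, then $B_{q,d}$ is affine of dimension at most $d$, and Fact \ref{fact:artin} gives the vanishing for $i>d$ as well. The first page of the spectral sequence of the filtration then consists of a single row, which is the stated complex.
\end{proof}

\subsection{The role of the hypotheses}

\begin{example}
The transversality in Definition \ref{def:corr}(2) is needed over $X\setminus B$, even though $Z_q$ does not meet the preimage of this set. Let $X=\PP^2$, $B=X\setminus\{(1:0:0)\}$, $M=B\times X$ and $Y=\{x_1y_1+x_2y_2=0\}$. All the hypotheses hold, except that $Y\to X$ is not smooth over $(1:0:0)$. Here $Z_q\cong B$ is a connected surface, while $Y_q$ is a disjoint union of $q+1$ affine lines. So $H^1(Z_q,Y_q)\neq0$ for every $q$.
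\end{example}

\begin{example}
The coefficients must be prime to $p$. In Theorem \ref{thm:fermat}, take $B=\A^2$, so that $B\cap H_q$ is the zero set of $h=1+x^{q+1}+y^{q+1}$. The degree of $h$ is prime to $p$, so the covering $z^p-z=h$ of $\A^2$ is non-trivial. It splits over $B\cap H_q$. Hence the restriction map on $H^1(-,\Z/p)$ is not injective for any $q$.
\end{example}

\begin{example}
The lower bound on $q$ must depend on $B$. For any given $q$, the conclusion of Theorem \ref{thm:fermat} fails for $B=\PP^N\setminus H_q$ and $\cF=\Lambda\neq0$.
\end{example}

\end{document}
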